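# On the Bloch–Kato conjecture for GSp(4) × GL(2) × GL(2) and Artin twists of abelian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove cases of the Bloch–Kato conjecture in analytic rank 0 for the 16-dimensional Galois representations attached to $\mathrm{GSp}_4\times\mathrm{GL}_2\times\mathrm{GL}_2$. In singular weights, this gives the rank part of the Birch–Swinnerton-Dyer conjecture in analytic rank 0 for modular abelian surfaces twisted by certain self-dual 4-dimensional Artin representations.

## 1. Introduction

Diagonal cycles for $\mathrm{GSp}_4\times\mathrm{GL}_2\times\mathrm{GL}_2$ were introduced by Loeffler and Zerbes in [LZ2], and their $p$-adic regulators were computed in [LZ3]. The intended application is the Bloch–Kato conjecture for the degree 16 $L$-function. Three obstacles separate the regulator formula from this application. The formula concerns non-critical values, the cycles are not known to form an Euler system, and the $p$-adic $L$-function interpolates a Gross–Prasad period rather than an $L$-value.

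In this paper we obtain the application, both in regular weights and in the singular weights attached to abelian surfaces and Artin representations.

**Theorem A.** *Let $A/\mathbf Q$ be a modular abelian surface. Suppose that $\mathrm{End}(A_{\overline{\mathbf Q}})=\mathbf Z$, or that $A$ is the Weil restriction of a non-CM elliptic curve over a quadratic field which is not a $\mathbf Q$-curve. Let $\rho_1,\rho_2$ be odd irreducible 2-dimensional Artin representations, unramified at the bad primes of $A$, with $\det\rho_1\cdot\det\rho_2=1$. Let $F$ be the field they cut out, and $\rho$ an irreducible constituent of $\rho_1\otimes\rho_2$ of dimension at least 2. If $L(A,\rho_1\otimes\rho_2,1)\ne0$, then:*

1. *$\rho$ does not occur in $A(F)\otimes\mathbf C$.*
2. *The $\rho$-part of $\mathrm{Sha}(A/F)[p^\infty]$ is finite for every sufficiently large $p$ such that $A$ is ordinary at $p$, $\rho_1(\mathrm{Frob}_p)$ is not scalar, and $p\nmid\#A(\mathbf F_{\mathfrak p})$ for the primes $\mathfrak p\mid p$ of $F$. These $p$ have positive lower density.*

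**Corollary B.** *Let $A$ be as above and $K$ a real quadratic field. Let $\chi_+$ be a totally even and $\chi_-$ a totally odd ring class character of $K$, factoring through a ring class field $F$ unramified at the bad primes of $A$. Suppose $L(A/K,\chi_+,1)L(A/K,\chi_-,1)\neq0$. Then each $\chi\in\{\chi_+,\chi_-\}$ with $\chi^2\ne1$ is absent from $A(F)\otimes\mathbf C$.*

**Theorem C.** *Let $\Pi$ be a generic cuspidal representation of $\mathrm{GSp}_4$ of general type, with trivial central character and weight $k_1\ge k_2\ge4$. Let $g_1,g_2$ be newforms with inverse characters, levels prime to that of $\Pi$, and weights $c_1+c_2\le k_1-k_2+2$. Let $V$ be the associated self-dual 16-dimensional $p$-adic representation. Suppose that $V$ is residually absolutely irreducible and that $p$ satisfies Assumption 2.3.1. If $L(\Pi\times g_1\times g_2,\frac12)\ne0$, then $H^1_{\mathrm f}(\mathbf Q,V)=0$.*

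**Relation to other work.** For elliptic curves over $\mathbf Q$, the Mordell–Weil statements are due to Darmon and Rotger [DR]. Loeffler and Zerbes treat $\mathrm{GSp}_4$ and $\mathrm{GSp}_4\times\mathrm{GL}_2$ by Euler systems [LZ1, LZ4]. They reach untwisted abelian surfaces in [LZ5], assuming a smoothness property of the eigenvariety which we do not need. The level-raising results of [LTXZZ] and [Swe] concern regular weights. Many abelian surfaces are known to be modular by [BCGP].

**Strategy.** Suppose that $s$ is a non-zero Selmer class. We move to large weights, where diagonal cycles exist, by a congruence modulo $p^n$. We then deform $g_1$, allowing ramification at auxiliary primes, so that $s$ survives as a global class but is no longer crystalline. Global duality forces the logarithm of the diagonal cycle to vanish. By the regulator formula, the Gross–Prasad period is then divisible by $p^n$ for every $n$. In §3 we show that this period is non-zero.

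The lifting argument is in the tradition of [TW], [Ram] and [KLR]. Its distinguishing feature is that a cohomology class is lifted along with the representation.

**Inputs and limitations.** We use Arthur's classification [Art]. The regulator formula is stated in [LZ3] under an eigenspace vanishing conjecture. That conjecture enters only through results on $\Pi$ imported from [LZ1], and the final version of [LZ1] removes it when $k_1-k_2\ge3$. We use the formula only in that range. Our method does not reach the 1-dimensional constituents of $\rho_1\otimes\rho_2$.

## 2. Preliminaries

### 2.1. Conventions

Let $G=\mathrm{GSp}_4$, $H=\mathrm{GL}_2\times_{\mathrm{GL}_1}\mathrm{GL}_2$ and $\widetilde G=G\times\mathrm{GL}_2\times\mathrm{GL}_2$, with $H$ embedded in $G$ and $\widetilde G$ as in [LZ3]. Write $Z$ for the scalar matrices.

Fix an isomorphism $\mathbf C\cong\overline{\mathbf Q}_p$. Let $L/\mathbf Q_p$ be a finite extension, enlarged when necessary, with integers $\mathcal O$ and residue field $\mathbf F$. We write $\Gamma_E$ for the absolute Galois group of a field $E$, $\Gamma_v$ for that of $\mathbf Q_v$, and $\Gamma_S$ for the maximal quotient of $\Gamma_{\mathbf Q}$ unramified outside $S$ and $\infty$. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $+1$.

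Cohomology at a non-neat level means the invariants from a neat normal subgroup of index prime to $p$. The cohomological and unitary actions of $\widetilde G(\mathbf A_{\mathrm f}^p)$ differ by norm characters. Their values are $p$-adic units, and we suppress them.

### 2.2. Automorphic representations

Let $\Pi$ be a globally generic cuspidal representation of $G$ with trivial central character, weight $(k_1,k_2)$ and conductor $N_0$, whose lift $\tau$ to $\mathrm{GL}_4$ is cuspidal. For $i=1,2$, let $\Sigma_i$ be generated by a newform $g_i$ of weight $c_i\geq1$, level $N_i$ and character $\chi_i$. We assume $\chi_1\chi_2=1$ and $(N_0,N_1N_2)=1$, and put $N=N_0N_1N_2$. There are two cases:

- **(R)** $k_2\ge4$ and $c_1+c_2\le k_1-k_2+2$.
- **(S)** $(k_1,k_2,c_1,c_2)=(2,2,1,1)$, and the local parameters of $\tau$ are those of an abelian surface $A/\mathbf Q$. This is what we mean by saying that $A$ is modular.

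In both cases all local components are tempered.

**Theorem 2.2.1** (local Gross–Prasad; [MW], [Che]). *Let $\phi$ and $\phi'$ be generic local parameters for an odd and an even special orthogonal group, with $\det\phi'=1$.*

1. *Exactly one pair in the relevant Vogan packet has a non-zero Bessel functional, and this functional is unique up to scalars. The odd member of the pair is generic if and only if $\phi_i\otimes\phi'$ has root number $+1$ for every irreducible symplectic summand $\phi_i$ of $\phi$.*
2. *A standard module has the same Bessel multiplicities as the tempered representation on the orthogonal factor of its inducing datum.*

**Note 2.2.2.** The root number condition holds for $\tau$ and $\Sigma_1\boxtimes\Sigma_2$ at every place. At $\ell\nmid N_0$, the parameter $\phi$ has no irreducible symplectic summand. At $\ell\mid N_0$, the parameter $\phi'$ has the form $Y\oplus Y^*$. At infinity, the Hodge numbers of $\phi$ are half-integers exceeding those of $\phi'$ in absolute value, which gives the sign $+1$.

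### 2.3. Galois representations

Let $\rho_\Pi$ and $\rho_i$ be lattices in the Galois representations of $\Pi$ and $g_i$. We normalise them to have Hodge–Tate weights $\{0,k_2-2,k_1-1,k_1+k_2-3\}$ and $\{0,c_i-1\}$. Put
$$h=\tfrac12(k_1+k_2+c_1+c_2-6),\qquad T=\rho_\Pi\otimes\rho_1\otimes\rho_2(-h).$$
There is a perfect alternating pairing $T\times T\to\mathcal O(1)$ under the assumptions below. Let $V=T[1/p]$ and $\overline V=T\otimes\mathbf F$. Let $\mathfrak g=\mathrm{ad}^0\bar\rho_1$, acting on $\overline V$ through the factor $\bar\rho_1$.

If $\Pi$ is ordinary at $p$, then $\rho_\Pi$ has a $\Gamma_p$-stable Lagrangian $\mathcal F^+\rho_\Pi$ carrying the two largest weights [Urb]. It induces a Lagrangian $\mathcal F^+T$, which carries exactly the positive weights of $V$.

**Assumption 2.3.1.** We have $p>2(k_1+k_2)$ and $p\nmid N\varphi(N)$, and the following hold.

- **(H1)** $\Pi$ is Borel-ordinary and $g_1$ is ordinary at $p$. The ratio of the two characters in $\bar\rho_1|_{\Gamma_p}$ is not $1$ or $\bar\varepsilon^{\pm1}$.
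- **(H2)** $\bar\rho_\Pi$, $\bar\rho_2$ and $\bar\rho_1|_{\Gamma_{\mathbf Q(\mu_p)}}$ are absolutely irreducible. The Galois groups of $\mathbf Q(\mu_{p^\infty})$ and $\mathbf Q(\mu_{p^\infty},\bar\rho_1,\bar\rho_2)$ have the same image under $\bar\rho_\Pi$, and this image contains the diagonal torus of $\mathrm{Sp}_4(\mathbf F_p)$. Some element of $\Gamma_{\mathbf Q}$ acts by scalars on $\bar\rho_\Pi,\bar\rho_1,\bar\rho_2$ and non-trivially on $\mu_p$.
- **(H3)** $H^0(\mathbf Q_\ell,\overline V)=0$ for $\ell\mid N$, and $H^0(\mathbf Q_p,\overline V/\mathcal F^+)=0$.

We fix an unramified rank one quotient of $\rho_1|_{\Gamma_p}$, with Frobenius eigenvalue $\mathfrak a$.

**Definition 2.3.2.** An element $\sigma\in\Gamma_{\mathbf Q(\mu_p)}$ is *good* if $\bar\rho_\Pi(\sigma)$ and $\bar\rho_1(\sigma)$ each have distinct eigenvalues and $\overline V^{\sigma}=0$. A prime $q\nmid Np$ is *good* if its Frobenius is good. The letter $Q$ denotes a finite set of good primes, and also their product.

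By self-duality, $\overline V$ and all its deformations have trivial local cohomology at good primes and at primes dividing $N$.

### 2.4. Statement of the main theorem

Fix a $\Gamma_{\mathbf Q}$-direct summand $T_0$ of $T$ whose reduction $\overline V_0$ satisfies
$$\overline V_0\text{ is irreducible},\qquad \mathrm{Hom}_{\Gamma_{\mathbf Q}}(\overline V_0,\overline V)=\mathbf F,\qquad \mathfrak g\cdot\overline V_0=\overline V.\tag{2.1}$$

**Theorem 2.4.1.** *Suppose Assumption 2.3.1 holds and $L(\Pi\times\Sigma_1\times\Sigma_2,\frac12)\ne0$. Then $H^1_{\mathrm f}(\mathbf Q,T_0[1/p])=0$.*

Theorem C is case (R) with $T_0=T$. The hypotheses of Theorem 2.4.1 are in force in §§3–7.

## 3. Non-vanishing of the Gross–Prasad period

Let $\mathcal P$ be the linear form on $\Pi\otimes\Sigma_1\otimes\Sigma_2$ given by integration over $Z(\mathbf A)H(\mathbf Q)\backslash H(\mathbf A)$.

**Theorem 3.0.1.** *We have $\mathcal P\ne0$.*

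Jiang and Zhang [JZ] reduce this to the non-vanishing of a Fourier coefficient of a residual Eisenstein series, which we verify here. A different approach is proposed in [MaW].

### 3.1. The residual representation

Identify $H/Z$ with $\mathrm{SO}(\mathcal V_4)$, where $\mathcal V_4$ is split. Let $\sigma$ be an irreducible constituent of the space of cusp forms obtained by restricting $\Sigma_1\boxtimes\Sigma_2$. Put $\mathcal V=X\oplus\mathcal V_4\oplus X^*$ with $X$ isotropic of dimension 4, and let $P\subset\mathrm{SO}(\mathcal V)$ be the stabiliser of $X$.

Let $\mathcal R$ be the space of residues at $s=\frac12$ of the smooth Eisenstein series induced from $\tau|\det|^s\otimes\sigma$. It is non-zero, because $L(\tau\times\sigma,\frac12)\ne0$ and $L(\tau,\wedge^2,s)$ has a pole at $s=1$ [JZ, §5]. It is a quotient of the standard module at $s=\frac12$. Its constant term along $P$ lies in the induced representation at $s=-\frac12$, and its constant terms along the other classes of maximal parabolics vanish.

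Let $e=(e_1,\dots,e_r)$ be a basis of an isotropic subspace, and let $v\in e^\perp/\langle e\rangle$. For $\varphi\in\mathcal R$, write $\varphi_{e;v}$ for the Fourier coefficient along the unipotent radical of the stabiliser of the flag defined by $e$, with respect to the character
$$n\mapsto\psi\Big(\sum_{i=1}^r\text{coefficient of }e_i\text{ in }ne_{i+1}\Big),\qquad e_{r+1}=v.$$
If $v$ is anisotropic, we call this a *Bessel coefficient of depth $r$*.

**Proposition 3.1.1** ([JZ, §6]). *The Bessel coefficients of $\mathcal R$ of depth greater than 3 vanish. If one of depth 3 is non-zero, then some cuspidal representation $\pi'$ of $\mathrm{SO}(\mathcal V_4\oplus\text{line})$ with parameter $\tau$ has a non-zero period against $\sigma$ or its outer conjugate.*

After scaling the quadratic form, such a $\pi'$ is a representation of $G/Z$ with a non-zero period against $\Sigma_1\boxtimes\Sigma_2$. It is generic everywhere by Theorem 2.2.1 and Note 2.2.2, so it equals $\Pi$. We therefore assume, for a contradiction, that
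$$\text{all Bessel coefficients of }\mathcal R\text{ of depth at least 3 vanish.}\tag{3.1}$$

### 3.2. A non-zero Fourier coefficient

Consider a decomposition $\mathcal V=\mathcal V_a\perp\mathcal V_b$ with dimensions $2k+1$ and $2m+1$. Choose bases $(a_i)_{|i|\le k}$ and $(b_j)_{|j|\le m}$ in which the forms are antidiagonal. Identify $\mathfrak{so}(\mathcal V)$ with $\wedge^2\mathcal V$. Let $\mathfrak n_a$ be spanned by the $a_i\wedge a_{i'}$ with $i+i'\ge1$, and define $\mathfrak n_b$ similarly. Let $\lambda$ be a linear form which is non-zero on each $a_i\wedge a_{1-i}$ and $b_j\wedge b_{1-j}$, and zero on the other basis vectors.

**Definition 3.2.1.** A set $I$ of pairs $(i,j)$ is *admissible* if:

- it is stable under increasing $i$ or $j$;
- for distinct $(i,j),(i',j')\in I$, if one of $i+i'$ and $j+j'$ is zero, then the other is at least 2.

In that case
$$\mathfrak u(I)=\mathfrak n_a\oplus\mathfrak n_b\oplus\langle a_i\wedge b_j:(i,j)\in I\rangle$$
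is a Lie algebra, on which $\lambda$ is a character. We say that $I$ *occurs* if the Fourier coefficient along $\exp\mathfrak u(I)$ with character $\psi\circ\lambda$ is non-zero on $\mathcal R$. Put $I_0=\{(i,j):i\ge1\}$.

We use the root exchange lemma [GRS, §7.1] in the following form. Suppose $\mathfrak c+\langle x\rangle$ and $\mathfrak c+\langle y\rangle$ are unipotent Lie algebras on which $\lambda$ is a character, with $[x,y]\in\mathfrak c$ and $\lambda([x,y])\ne0$. Then each of the two Fourier coefficients is an adelic integral of translates of the other.

**Proposition 3.2.2.** *For $(k,m)=(1,4)$ and a suitable decomposition, $I_0$ occurs.*

*Proof.* Take $X=\langle b_4,\dots,b_1\rangle$ and $\mathcal V_4=\mathcal V_a\oplus\langle b_0\rangle$. Choose $a_0$ so that $\sigma$ is generic for the character defined by $(a_1;a_0)$. Let $\Phi$ be the restriction of $\varphi_{a_1;a_0}$ to $\mathrm{SO}(\mathcal V_b)=\mathrm{SO}_9$. We must show that some $\Phi$ has a non-zero Whittaker coefficient.

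*The constant term.* Let $P'\subset\mathrm{SO}_9$ be the stabiliser of $X$. To compute $\Phi_{P'}$, exchange $a_1\wedge X^*$ for $a_0\wedge X$, and expand along $a_{-1}\wedge X$. Expand each non-trivial term further along the mirabolic subgroup of $\mathrm{GL}(X)$. The resulting terms are Bessel coefficients of depth 5, or contain a constant term along the stabiliser of a smaller isotropic subspace. They all vanish, so
$$\Phi_{P'}(g)=\int_{X^*(\mathbf A)}(\varphi_P)^{\mathrm{Wh}}\big(\exp(a_1\wedge x)g\big)\,dx,$$
where $\mathrm{Wh}$ is the Whittaker coefficient on $\sigma$. Since root exchange is invertible, this is non-zero for some $\varphi$.

The exponent of $|\det|$ on $\mathrm{GL}(X)$ is $-\frac12+\frac72-1=2$, which is that of $\delta_{P'}^{1/2}$. Hence $\Phi_{P'}$ lies in the tempered representation $\mathcal I=\mathrm{Ind}_{P'}^{\mathrm{SO}_9}\tau$.

Each local constituent of the image of $\varphi\mapsto\Phi_{P'}$ has a Bessel functional with the standard module of $\mathcal R$. By Theorem 2.2.1(2) it has one with $\sigma_v$, so it is generic by Theorem 2.2.1(1) and Note 2.2.2. Thus $\Phi_{P'}$ lies in the generic constituent $\mathcal I^{\mathrm{gen}}$.

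*The Eisenstein series.* For $f\in\mathcal I^{\mathrm{gen}}$, let $E(f)$ be its Eisenstein series. As $L(\tau,\mathrm{Sym}^2,s)$ is finite at $s=1$, Shahidi's formula shows that the Whittaker coefficient of $E(f)$ is not identically zero when $f\ne0$. The intertwining operator acts on $\mathcal I^{\mathrm{gen}}$ by a sign, which must be $+1$ since $E(f)\ne0$. So $E(f)_{P'}=2f$. Fix $\Phi$ with $f=\Phi_{P'}\ne0$. Then $\Phi'=\Phi-\frac12E(f)$ has zero constant term along $P'$.

*Separating the two terms.* By [Art] and the Jacquet–Shalika theorem, $(\mathrm{GL}_4,\tau)$ is the only cuspidal datum of $\mathrm{SO}_9$ which induces a representation nearly equivalent to $\mathcal I$. In particular, no cuspidal representation is nearly equivalent to $\mathcal I$. By [BLZZ, §3], the Schwartz algebra of the level of $\Phi$ has a multiplier $\mu$ with two properties: $\mu\star t$ acts on $\mathcal I^{\mathrm{gen}}$ as $t$ does, and it kills the $L^2$-component of every other cuspidal datum with proper Levi subgroup.

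Therefore $(\mu\star t)\Phi'$ is orthogonal to all pseudo-Eisenstein series from proper parabolics, and
$$(\mu\star t)\Phi=\tfrac12E(tf)+(\text{a cuspidal function}).$$
Suppose the Whittaker coefficient of $\Phi$ vanished identically. Expanding the cuspidal function spectrally and using linear independence of Hecke characters, we would obtain the same for $E(tf)$, for every $t$. This is false. ∎

### 3.3. Exchange of roots

**Lemma 3.3.1.** *For $(k,m)=(1,4)$ or $(2,3)$, the set $I_*=\{j\ge m-1\}\cup\{i\ge1,\ j\ge3-m\}$ does not occur.*

*Proof.* Put $e=(b_m,b_{m-1},b_{m-2})$. First let $v\neq0$ be isotropic, and expand $\varphi_{e;v}$ along $v\wedge v^\perp$ as a sum of terms $\varphi_{e,v;v'}$. Those with $v'$ anisotropic vanish by (3.1). Those with $v'\ne0$ isotropic expand into Bessel coefficients of depth 5 and vanishing constant terms. Only $v'=0$ survives, so $\varphi_{e;v}$ is left invariant under the adelic points of $\exp(v\wedge v^\perp)$.

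Suppose $I_*$ occurs. The set $I_*\cup\{(0,m-2)\}$ is admissible. By Fourier expansion, its coefficient is non-zero for some value of $\lambda(a_0\wedge b_{m-2})$. This coefficient has as an inner integral the sum
$$\sum_{v\in v_0+\langle a_1,\dots,a_k\rangle}\varphi_{e;v},\qquad v_0=c\,b_{m-3}+c'a_0,\quad c\ne0.$$
All these $v$ have the same norm, so $v_0$ is isotropic by (3.1). Thus $c'=0$ if $m=4$, and $c'\ne0$ if $m=3$.

Put $y=b_0$ if $m=4$, and $y=a_1$ if $m=3$. Let $Y=\langle v_0,a_1,\dots,a_k\rangle$. The algebra $\mathfrak r=Y\wedge y+Y\wedge Y$ lies in $\mathfrak u(I_*)$ and kills every $v$ in the sum. Moreover $\lambda(v\wedge y)=\lambda(v_0\wedge y)\ne0$. By the invariance proved above, each term integrates to zero along $\exp\mathfrak r$, which is a contradiction. ∎

*Proof of Theorem 3.0.1.* Write $y\to x$ for the replacement of the pair $y$ by the pair $x$. In each move below, both sets are admissible and the bracket of the two vectors is a simple root vector of $\mathfrak n_a$ or $\mathfrak n_b$. So root exchange applies.

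For $(k,m)=(2,3)$, the moves
$$(1,-3)\to(0,3),\quad(1,-2)\to(0,2),\quad(2,-3)\to(-1,3),$$
$$(2,-2)\to(-2,3),\quad(1,-1)\to(-1,2),\quad(2,-1)\to(-2,2)$$
take $I_0$ to $I_*$. Hence $I_0$ does not occur for any decomposition of this type.

For $(k,m)=(1,4)$, start from Proposition 3.2.2 and make the moves $(1,-4)\to(0,4)$ and $(1,-3)\to(-1,4)$. Adjoin $(0,3)$ by Fourier expansion, obtaining a non-zero coefficient for some value $c=\lambda(a_0\wedge b_3)$. If $c=0$, the move $(1,-2)\to(-1,3)$ gives $I_*$, which is impossible.

If $c\ne0$, then $\lambda(b_3\wedge\cdot)$ is given on $\langle b_{\pm4},b_{\pm3}\rangle^\perp$ by an anisotropic vector $v$. This vector is a combination of $b_2$ and $a_0$ with both coefficients non-zero. Put $\mathcal V'=v^\perp\cap\langle a_0,b_2,\dots,b_{-2}\rangle$. Exchange $a_1\wedge b_{-2}$ for $a_{-1}\wedge b_3$, retaining $a_1\wedge\mathcal V'$. The result is the coefficient of $I_0$ for the decomposition
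$$\langle b_4,b_3,v,b_{-3},b_{-4}\rangle\perp\big(\langle a_1\rangle\oplus\mathcal V'\oplus\langle a_{-1}\rangle\big)$$
of type $(2,3)$. Indeed, the new simple root vector is $a_1\wedge(b_{-2}+c''a_0)$ with $c''\ne0$, and $\lambda$ is non-zero on it. This contradicts the previous case, so (3.1) is false. ∎

## 4. Coherent cup products

### 4.1. Higher Hida theory

Fix a level $K_0\subset G(\mathbf A_{\mathrm f}^p)$ at which $\Pi$ has invariants, which is maximal outside $N_0$ and contains the central units. Let $X$ now denote a toroidal compactification over $\mathbf Z_p$ of the Siegel threefold of level $K_0\mathrm{Kl}(p)$, with boundary $D$. Its interior parametrises pairs $(\mathcal A,C)$ with $C$ of order $p$. Put $\omega=\det\omega_{\mathcal A}$, and let $\mathfrak X$ be the formal locus where $C$ is multiplicative.

For a weight $k=(k_1,k_2)$, let $\mathfrak F(k)$ be the $p$-adic sheaf of weight $(k_1,4-k_2)$ in [LPSZ]. It is the tensor product of $\omega^{4-k_2}$ with the sheaf of functions of weight $k_1+k_2-4$ on the Igusa tower. Put
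$$M(k)=eH^1(\mathfrak X,\mathfrak F(k)(-D))\otimes\mathcal O,$$
where $e$ is the ordinary projector of the Klingen operator $U$.

**Theorem 4.1.1** ([Pil, Theorem 1.1 and §10], [LPSZ, Theorem 3.6]). *Let $k_1\ge k_2$, with $k_2=2$ or $k_2\ge4$.*

1. *$M(k)$ is finitely generated, and its formation commutes with reduction modulo $p^n$.*
2. *If $k_2\ge4$, then $M(k)$ is a lattice in the ordinary part of the classical cuspidal $H^1$ of weight $(k_1,4-k_2)$.*
3. *$M(2,2)=eH^1(\mathfrak X,\omega^2(-D))\otimes\mathcal O$.*
4. *The correspondence defining $U$ preserves the Hasse invariant $\mathrm{Ha}$. Hence $U$ commutes with $\mathrm{Ha}^{p^{n-1}}$ modulo $p^n$.*

### 4.2. Classicity in weight (2,2)

We need the analogue of (2) in case (S). We show that $U$ lowers pole orders, as is done for modular curves in [BP].

**Proposition 4.2.1.** *The restriction map $eH^1(X_L,\omega^2(-D))\to M(2,2)[1/p]$ is an isomorphism.*

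*Proof.* The scheme $X$ is semistable. The complement of the multiplicative locus in its special fibre is a Cartier divisor $E$, whose local equation has valuation $s=1-\deg C$. Here $\deg$ is the degree of a finite flat group scheme, with $\deg\mu_p=1$. The dualising sheaf of $X$ is $\omega^3(-D+\kappa E)$ for some integer $\kappa$.

Put $\mathcal L_a=\omega^2(-D+aE)$. We claim that for large $a$, the operator $U$ extends to a map $R\Gamma(X,\mathcal L_a)\to R\Gamma(X,\mathcal L_{a-1})$. Granting this, $eH^1(X,\mathcal L_a/p^n)$ is independent of large $a$. It then equals its direct limit $eH^1(\mathfrak X,\omega^2(-D)/p^n)$, and the proposition follows by taking the limit over $n$.

The correspondence parametrises Lagrangians $J\subset\mathcal A[p^2]$ with $\mathcal A[p]=C\oplus J[p]$ generically. Its projections $p_1,p_2$ give $(\mathcal A,C)$ and $(\mathcal A/J,C')$, where $C'$ is the image of $C$. The operator $U$ is $p^{-5}$ times pullback by the isogeny, followed by the trace of $p_1$. Taking a normal model of the correspondence, it suffices to check integrality at the generic points of its special fibre.

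At such a point put $t=\deg(pJ)$ and $s'=1-\deg C'$. Duality gives
$$\deg(\mathcal A[p]/J[p])=1-t,\qquad \deg J=1+t+s'.$$
The generic isomorphisms $C\to\mathcal A[p]/J[p]\to C'$ give $s\ge t\ge s'$. By Oort–Tate theory, the first acts on conormal modules by an element of valuation $(s-t)/(p-1)$. This map factors through $\omega_{\mathcal A}/p$, so it is divisible by an element of valuation $t$ in the module $\omega_C$ of length $1-s$. Therefore
$$s-s'\ge(p-1)\min(s',1-s).\tag{4.1}$$

Let $\delta_i\ge0$ be the valuation of the different of $p_i$. The Kodaira–Spencer isomorphism gives
$$\delta_2=\delta_1+3\deg J-6+\kappa(s-s').$$
The map $p_2^*\mathcal L_a\to p_1^!\mathcal L_{a-1}$ has valuation
$$w=\delta_1+2\deg J-5+(a-1)s-as'.$$
The inequalities $\delta_1\ge0$ and $\delta_2\ge0$ give respectively
$$w\ge(a-4)(s-s')-3(1-s),\qquad w\ge(a-2-\kappa)(s-s')-3s'.$$
By (4.1), we have $w\ge0$ once $a\ge\max(5,\kappa+3)$. ∎

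In both cases, choose a class of $\Pi$ in coherent $H^2$ of level $K_0\mathrm{Kl}(p)$ which is an ordinary eigenvector for the transpose of $U$. After scaling, it defines by Serre duality a Hecke eigenfunctional $\eta:M(k)\to\mathcal O$.

### 4.3. Periods

Put $N^\sharp=\mathrm{cond}(\bar\rho_1)\prod_{\ell\mid N}\ell^{\dim\bar\rho_1^{I_\ell}}$. Let $K_1(Q)$ and $K_2$ be the levels $\Gamma_1(N^\sharp)\cap\Gamma_0(Q^2)$ and $\Gamma_1(N_2)$. A superscript $[r]$ denotes removal of the Fourier coefficients of index not prime to $r$. The form $g_1^{[NQ]}$ has level $K_1(Q)$.

For $\gamma\in\widetilde G(\mathbf A_{\mathrm f}^p)$ supported at the primes dividing $NQ$, put
$$K_\gamma=H(\mathbf A_{\mathrm f}^p)\cap\gamma\,(K_0\times K_1(Q)\times K_2)\,\gamma^{-1}.$$
Let $\xi_\ell\in G(\mathbf Z_\ell)$ be the element $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ of the Siegel Levi, and put $K_\Delta(\ell^r)=H(\mathbf Z_\ell)\cap\xi_\ell\mathrm{Kl}(\ell^r)\xi_\ell^{-1}$.

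The construction of [LPSZ, §4], translated by $\gamma$ and followed by $e$, gives a pushforward $\iota_{\gamma,*}$ from the ordinary locus of the Shimura variety of $H$ of level $K_\gamma K_\Delta(p)$. It sends a pair of integral $p$-adic cusp forms of total weight $k_1-k_2+2$ to $M(k)$. For cusp forms $G_1,G_2$ of levels $K_1(Q),K_2$ and weights $c_1,c_2$, define
$$\Theta_\gamma(G_1,G_2)=\iota_{\gamma,*}\big(\theta^{u}G_1^{[p]}\boxtimes G_2^{[p]}\big),\qquad u=\tfrac12(k_1-k_2+2-c_1-c_2).$$
This also makes sense in weights for which $u<0$. Put
$$P_\gamma(Q)=\eta\big(\Theta_\gamma(g_1^{[NQ]},g_2)\big)\in\mathcal O.$$

For $\ell\nmid N$, write $\Pi_\ell$ as a Klingen induction $\chi\rtimes\pi$, with parameter $\pi\oplus\chi\pi$. Let $f_0$ be the spherical vector, and $f_r$ its restriction to $P_{\mathrm{Kl}}\mathrm{Kl}(\ell^r)$, extended by zero. The $f_r$ with $r\geq1$ are trace-compatible eigenvectors for the transpose of $U$. At $p$ we choose the presentation for which they are ordinary. Put
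$$v_\ell=\xi_\ell f_2\otimes W_1^{\mathrm{dep}}\otimes W_2^{\mathrm{dep}},$$
where $W_i^{\mathrm{dep}}$ has Kirillov function $\mathbf 1_{\mathbf Z_\ell^\times}$.

**Proposition 4.3.1.** *There is a constant $\Omega\ne0$, independent of $\gamma$ and $Q$, such that*
$$P_\gamma(Q)=\Omega\cdot\mathrm{vol}(K_\gamma)^{-1}\,\mathcal P(\gamma\phi_Q).$$
*Away from $p$ and $\infty$, the vector $\phi_Q$ is $\eta\otimes g_1^{[NQ]}\otimes g_2$. Its component at $p$ is $v_p$, and the invariant functional at $\infty$ is non-zero on its archimedean component.*

*Proof.* The formula is the expression of the cup product as a period integral in [LPSZ, §§4–7]; see also [LZ2, §4]. In case (S) we have $u=0$, and Proposition 4.2.1 replaces their classicity theorem. The archimedean functional is given by Novodvorsky's integral, which on this vector is a non-zero product of Gamma factors [Mor], [LPSZ, §8]. Moriyama's formula includes limits of discrete series; see [LZ5, §3.3]. ∎

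### 4.4. Test data at auxiliary primes

The next computation is a variant of those in [LPSZ, §8] and [Loe]. We give it because the volume factor matters.

**Lemma 4.4.1.** *Let $\ell\nmid N$, let $\mathfrak z\neq0$ be an $H(\mathbf Q_\ell)$-invariant functional, and let $v_{\mathrm{sph}}$ be the spherical vector. Then $\mathfrak z(v_{\mathrm{sph}})\ne0$, and*
$$[H(\mathbf Z_\ell):K_\Delta(\ell^2)]\,\mathfrak z(v_\ell)=\mathcal E_\ell\,\mathfrak z(v_{\mathrm{sph}}),\qquad\mathcal E_\ell=\frac{L(\mathrm{Ad}\,\pi\otimes\chi,1)}{L(\chi\pi\times\Sigma_{1,\ell}\times\Sigma_{2,\ell},\frac12)}.$$

*Proof.* By [KMS], we have $\mathfrak z(v_{\mathrm{sph}})\ne0$, and the normalised functional varies algebraically with the Satake parameters. So we may assume that $x=(\chi(\ell)/\ell)^{1/2}$ is small. With $\pi$ in its Whittaker model, we can then take
$$\mathfrak z(f\otimes W_1\otimes W_2)=\int_{ZN_H\backslash H}f(\xi_\ell^{-1}h)(1)\,W_1(h_1)W_2(h_2)\,dh.$$
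For $v_\ell$, the integrand is the characteristic function of $ZN_HK_\Delta(\ell^2)$.

Twist $\pi,\Sigma_{1,\ell},\Sigma_{2,\ell}$ to have trivial central character, and write $s_n$ for the trace of the $n$-th symmetric power of the Satake parameter. The Iwasawa decomposition gives
$$\mathfrak z(v_{\mathrm{sph}})=\sum_{n\ge0,\ a\in\mathbf Z}s_n(\pi)\,s_{n+|a|+a}(\Sigma_{1,\ell})\,s_{n+|a|-a}(\Sigma_{2,\ell})\,x^{n+2|a|}.$$
Summing the geometric series gives $\mathcal E_\ell^{-1}$. ∎

**Proposition 4.4.2.** *There is an integer $a\ge0$ such that, for every $Q$, some $P_\gamma(Q)$ divides $p^a$.*

*Proof.* Temperedness gives $\mathcal E_p\ne0$. By Theorem 3.0.1, multiplicity one and the last two results, some $P_{\gamma_0}(1)$ is non-zero. Choose $a$ so that it divides $p^a$.

Let $q$ be good. The reciprocal Euler factors in $\mathcal E_q$ are products of terms $1-y$. Modulo the maximal ideal, each $y^{\pm1}$ is an eigenvalue of Frobenius on $\overline V$, or a ratio of two different eigenvalues on $\bar\rho_\Pi$. So $\mathcal E_q$ is a unit.

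Since $q\equiv1\bmod p$, the Iwahori–Hecke algebra of $G(\mathbf Q_q)$ over $\mathbf F$ is the group algebra of the extended affine Weyl group. The residual Satake parameter is regular, so the Iwahori invariants of the residual principal series form an irreducible module. By Nakayama's lemma, $f_1$ is obtained from $f_0$ by an integral Hecke operator. The same then holds for $f_2$, which is a unit times a sum of translates of $f_1$. Likewise $W_2^{\mathrm{dep}}$ is an integral combination of the translates of the spherical vector by $\mathrm{diag}(q^{-i},1)$, for $0\le i\le2$.

Hence $v_q$ is obtained from $f_0\otimes W_1^{\mathrm{dep}}\otimes W_2^{\mathrm{sph}}$ by an $\mathcal O$-linear combination of cosets which is invariant under $K_\Delta(q^2)$. Group these cosets into orbits, for all $q\in Q$. Proposition 4.3.1 and Lemma 4.4.1 then express $P_{\gamma_0}(1)\prod_{q\in Q}\mathcal E_q$ as an $\mathcal O$-linear combination of the $P_\gamma(Q)$. ∎

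### 4.5. Change of weight

Fix $n>a$, and a multiple $d>k_1$ of $(p-1)p^{n+a}$. Put
$$k'=(k_1+4d,\ k_2+2d),\qquad c_i'=c_i+2d.$$
In these weights, $u$ becomes $u-d$ and $h$ becomes $h'=h+5d$.

Let $M'$ be the localisation of $M(k')$ at the maximal ideal of $\bar\rho_\Pi$. Let $S_2$ be the localisation of $S_{c_2'}(K_2,\mathcal O)$ at that of $\bar\rho_2$. Let $\mathbf T$ be the tensor product of the algebras generated on these modules by the Hecke operators away from $Np$. It acts on the lattice $\mathcal M=\mathrm{Hom}_{\mathcal O}(S_2,M')$. For $G$ of weight $c_1'$, write $\Theta_\gamma(G)=\Theta_\gamma(G,-)\in\mathcal M$.

**Proposition 4.5.1.** *The eigenvalues of $\Pi$ and $g_2$ define a homomorphism $x:\mathbf T\to\mathcal O/p^n$. There is an $x$-linear map $\lambda_x:\mathcal M\to\mathcal O/p^n$ such that, for all $Q$ and $\gamma$,*
$$G^{[p]}\equiv g_1^{[NQp]}\bmod p^n\quad\Longrightarrow\quad\lambda_x(\Theta_\gamma(G))=P_\gamma(Q).$$

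*Proof.* By Theorem 4.1.1, multiplication by $\mathrm{Ha}^{2d/(p-1)}$ gives a Hecke-equivariant map $M(k')/p^{n+a}\to M(k)/p^{n+a}$. The Hasse invariant restricts to the product of the two elliptic Hasse invariants. So, by the projection formula, this map matches the classes $\Theta_\gamma$ of forms with congruent $p$-depleted $q$-expansions.

Let $\eta'$ be its composite with $\eta$. Multiplying $g_1^{[N]}$ and $g_2$ by $E_{p-1}^{2d/(p-1)}$, we see that the image of $\eta'$ contains $p^a$. A Hecke operator which kills $M'$ therefore has eigenvalue on $\Pi$ divisible by $p^n$.

The projection $g_2'\in S_2$ of $g_2E_{p-1}^{2d/(p-1)}$ is congruent to $g_2$ modulo $p^n$. This gives $x$, and we put $\lambda_x(\Theta)=\eta'(\Theta(g_2'))$. ∎

The weight $k'$ is regular and $\bar\rho_\Pi$ is irreducible, so $M'[1/p]$ is spanned by cusp forms of general type. Thus $\mathbf T$ is reduced. Its points $y:\mathbf T\to\mathcal O$ correspond to pairs $(\Pi_y,g_y)$, where we take $\Pi_y$ generic. Each $\Pi_y$ has trivial central character and is Klingen-ordinary at $p$. It is also unramified at $p$, since $k_1'>k_2'$ [LPSZ, Proposition 3.2].

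**Proposition 4.5.2.** *There is a free $\mathbf T$-module $\mathbf U$ of rank 8 with a Galois action unramified outside $Np$, a perfect symmetric pairing with multiplier $\chi_1^{-1}\varepsilon^{2-c_1'}$, and a $\Gamma_p$-stable Lagrangian summand $\mathcal F^+\mathbf U$. It specialises, with its filtration, to $\mathbf U_y=\rho_{\Pi_y}\otimes\rho_{g_y}(-h')$ at each $y$, and to $\rho_\Pi\otimes\rho_2(-h)\bmod p^n$ at $x$.*

*Proof.* By residual irreducibility and Carayol's theorem, the two factors and their symplectic pairings are defined over $\mathbf T$, and their specialisations are determined by their traces.

The inertial characters of $\bar\rho_\Pi$ are the $\bar\varepsilon^i$ with $i=0,\ k_2-2,\ k_1-1,\ k_1+k_2-3$. The quotient $\rho_{\Pi_y}/\mathcal F^+$ has residual inertial determinant $\bar\varepsilon^{k_2-2}$. Since $p>2(k_1+k_2)$, it carries the first two characters, and these differ from the last two. So the characteristic polynomial of a lift of a generator of tame inertia factors over $\mathbf T$ into two coprime quadratics. The resulting summand specialises to $\mathcal F^+$ at every $y$ and at $x$. It is stable and Lagrangian because $\mathbf T$ is reduced and flat. ∎

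## 5. Deformation of cohomology classes

### 5.1. Statement

Let $B$ be an Artinian local $\mathcal O$-algebra with residue field $\mathbf F$, and $S$ a finite set of primes containing those dividing $Np$. Let $\delta:\Gamma_S\to\mathcal O^\times$ lift $\det\bar\rho_1$. Let $\mathbf U_B$ be a deformation to $B$ of the $\Gamma_S$-module $\bar\rho_\Pi\otimes\bar\rho_2(-h)$, together with its symmetric pairing, with multiplier $\varepsilon\delta^{-1}$.

A *pair* $(\varrho,s)$ over a quotient of $B$ consists of a deformation $\varrho$ of $\bar\rho_1$ with determinant $\delta$ and a class $s\in H^1(\mathbf U_B\otimes\varrho)$. We use this term for both local and global Galois groups.

**Theorem 5.1.1.** *Let $(\varrho_0,s_0)$ be a pair for $\Gamma_S$ over a quotient $B_0$ of $B$, whose residual class $\bar s$ is a non-zero element of $H^1(\Gamma_S,\overline V_0)$. For each $v\in S$, let $(\varrho_v,s_v)$ be a lift to $B$ of its restriction to $\Gamma_v$. Suppose that each $s_v$ comes from an isotropic $\Gamma_v$-submodule.*

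*Then, for some $Q$, the pair $(\varrho_0,s_0)$ lifts to a pair for $\Gamma_{S\cup Q}$ over $B$ whose restriction to $\Gamma_v$ is isomorphic to $(\varrho_v,s_v)$ for every $v\in S$.*

Choose $b\ge1$ so that $p^b$ kills $1+\mathfrak m_B$. In this section good elements are also required to fix $\mu_{p^b}$, and $Q$ is disjoint from $S$. Let $\Omega'=\mathbf Q(\bar\rho_\Pi,\bar\rho_1,\bar\rho_2,\mu_{p^b})$.

### 5.2. The residual image

**Lemma 5.2.1.**

1. *$H^1(\mathrm{Gal}(\Omega'/\mathbf Q),Y)=0$ for $Y=\overline V$ and $Y=\mathfrak g(1)$.*
2. *The intersection of the subspaces $(\sigma-1)\mathfrak g$, over good $\sigma$, is zero.*

*Proof.* By (H2), $\mathrm{Gal}(\Omega'/\mathbf Q)$ has a central element acting by $-1$ on $\overline V$, and one acting by a non-trivial scalar on $\mathfrak g(1)$. This gives (1).

Let $\sigma$ fix $\mu_{p^\infty}$, with $\bar\rho_1(\sigma)$ regular semisimple. By (H2), we may change $\bar\rho_\Pi(\sigma)$ to any diagonal element of $\mathrm{Sp}_4(\mathbf F_p)$ without changing $\bar\rho_1(\sigma)$ or $\bar\rho_2(\sigma)$. Since $p\ge11$, we may choose its entries to be distinct and to avoid the four eigenvalues of $(\bar\rho_1\otimes\bar\rho_2)(\sigma)$, a set closed under inversion. Then $\sigma$ is good.

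The subspace $(\sigma-1)\mathfrak g$ is the orthogonal of $\bar\rho_1(\sigma)$ for the trace form. By Dickson's classification, the semisimple elements of the irreducible group $\bar\rho_1(\Gamma_{\mathbf Q(\mu_{p^\infty})})$ span $M_2(\mathbf F)$. This gives (2). ∎

### 5.3. Cup products

For $\Delta=S$ or $Q$, let $H^i_\Delta(Y)$ be the cohomology of the mapping fibre of
$$C^\bullet(\Gamma_{S\cup Q},Y)\to\bigoplus_{v\in\Delta}C^\bullet(\Gamma_v,Y).$$
Poitou–Tate duality [Nek, Ch. 5–6] makes $H^i_S(Y)$ dual to $H^{3-i}_Q(Y^*(1))$. Since $\overline V$ has no local cohomology at $Q$, the space $H^2_S(\overline V)$ is dual to $H^1(\Gamma_S,\overline V)$ for every $Q$.

**Proposition 5.3.1.** *Let $s'\in H^1(\Gamma_S,\overline V)$ not be a multiple of $\bar s$. Then there exist $Q$ and $t\in H^1_S(\mathfrak g)$ with $\langle t\cup\bar s,s'\rangle\ne0$.*

*Proof.* Suppose not, and fix cocycles representing $\bar s$ and $s'$. Define
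$$\mu:\overline V\otimes\overline V\to\mathfrak g^*(1)=\mathfrak g(1),\qquad\mu(v,w)(A)=\langle Av,w\rangle.$$
At a good prime $q$, we have $\bar s|_{\Gamma_q}=du_q$ for a unique $u_q\in\overline V$. Up to sign, $\langle t\cup\bar s,s'\rangle$ is the pairing of $t$ with the class
$$\big(\mu(\bar s\cup s'),\ (\mu(u_q\cup s'))_{q}\big)\in H^2_Q(\mathfrak g(1)).$$
So this class vanishes for every $Q$. Hence there is a cochain $\phi$ on $\Gamma_{S\cup Q}$ with $d\phi=\mu(\bar s\cup s')$, such that $\phi-\mu(u_q\cup s')$ is a coboundary on $\Gamma_q$ for each $q\in Q$. In particular $\phi$ vanishes on inertia at $Q$, so it factors through $\Gamma_S$.

Only finitely many cochains on $\Gamma_S$ have the given coboundary. Choose a finite quotient of $\Gamma_S$ through which they all factor, as do $\bar s$, $s'$ and the action on $\Omega'$. By Chebotarev's theorem, we can choose $Q$ and the decomposition groups so that every good element of this quotient is one of the Frobenius elements. The resulting $\phi$ satisfies
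$$\phi(\sigma)-\mu\big((\sigma-1)^{-1}\bar s(\sigma),\,s'(\sigma)\big)\in(\sigma-1)\mathfrak g\qquad\text{for all good }\sigma.\tag{5.1}$$

Let $g,g'\in\Gamma_{\Omega'}$, and let $c$ be their commutator. Then $\bar s(c)=s'(c)=0$, and the equation for $d\phi$ gives
$$\phi(c)=\mu(\bar s(g'),s'(g))-\mu(\bar s(g),s'(g')),\qquad\phi(c\sigma)=\phi(c)+\phi(\sigma).$$
Comparing (5.1) for $\sigma$ and $c\sigma$, we find that $\phi(c)\in(\sigma-1)\mathfrak g$ for every good $\sigma$. So $\phi(c)=0$, by Lemma 5.2.1(2).

Let $W\subset\overline V_0\oplus\overline V$ be the span of the values of $(\bar s,s')$ on $\Gamma_{\Omega'}$. It is a Galois submodule, and we have shown that
$$\mu(v,w')=\mu(v',w)\qquad\text{for all }(v,w),(v',w')\in W.$$
By Lemma 5.2.1(1) and irreducibility, $W$ surjects onto $\overline V_0$. If $(0,w')\in W$, then $w'$ is orthogonal to $\mathfrak g\overline V_0=\overline V$, so $w'=0$. Thus $W$ is the graph of a Galois homomorphism $\overline V_0\to\overline V$, which is a scalar $\beta$ by (2.1). Then $s'-\beta\bar s$ vanishes on $\Gamma_{\Omega'}$, so it is zero by Lemma 5.2.1(1). This is a contradiction. ∎

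### 5.4. Proof of Theorem 5.1.1

*Reduction to a small extension.* At a good prime $q$, every deformation of $\bar\rho_1$ is a sum of two tame characters. It lifts to $B$, because $q\equiv1\bmod p^b$. The local class at $q$ is zero. So primes introduced at one step can be added to $S$ at the next. By induction, we may assume that the kernel of $B\to B_0$ is isomorphic to $\mathbf F$.

*Lifting the representation.* We seek a lift $\varrho$ together with lifts of the local identifications at $S$. The obstruction lies in $H^2_S(\mathfrak g)$. It maps to zero in $\bigoplus_{q\in Q}H^2(\Gamma_q,\mathfrak g)$, since unramified representations lift. By duality this map is injective, provided that $H^1(\Gamma_S,\mathfrak g(1))$ injects into $\bigoplus_{q\in Q}H^1(\Gamma_q,\mathfrak g(1))$.

This can be arranged as in [TW]. By Lemma 5.2.1, for any non-zero class $\phi$ there are $g\in\Gamma_{\Omega'}$ and a good $\sigma$ with $\phi(g)\notin(\sigma-1)\mathfrak g$. Primes with Frobenius $\sigma$ or $g\sigma$ then detect $\phi$. So lifts exist for $Q$ large, and they form a torsor under $H^1_S(\mathfrak g)$.

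*The obstruction to lifting the class.* Fix such a lift $\varrho$. Represent each $s_v$ by a cocycle with values in an isotropic submodule. Lift $s_0$ to a cochain $\tilde s$, and choose $\tilde u_v$ such that $\tilde s|_{\Gamma_v}=s_v+d\tilde u_v$ over $B_0$. Then
$$o(\varrho)=\big(d\tilde s,\ (\tilde s-s_v-d\tilde u_v)_{v\in S}\big)\in H^2_S(\overline V).$$
If $o(\varrho)=0$, we can correct $\tilde s$ to a cocycle with the required localisations.

We claim that $\langle o(\varrho),\bar s\rangle=0$. Consider the Selmer complex of $\mathbf U_B\otimes\varrho$ with local conditions $B\cdot s_v[-1]$ at $v\in S$ and zero at $Q$. These conditions are isotropic at the level of cochains. So the complex has a cup product with values in the compactly supported cochains of $B(1)$.

The data $(\tilde s,s_v,\tilde u_v)$ give a 1-cochain $\mathbf s$ in this complex, whose coboundary represents $o(\varrho)$. The class of $d(\mathbf s\cup\mathbf s)$ in $H^3_c(B(1))=B$ is zero, so
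$$\langle o(\varrho),\bar s\rangle-\langle\bar s,o(\varrho)\rangle=0.$$
The pairing on $\overline V$ is alternating, so graded commutativity gives $\langle\bar s,o(\varrho)\rangle=-\langle o(\varrho),\bar s\rangle$. Since $p$ is odd, the claim follows.

*Removing the obstruction.* Changing $\varrho$ by $t\in H^1_S(\mathfrak g)$ changes $o(\varrho)$ by $t\cup\bar s$. By the claim, these cup products lie in the annihilator of $\bar s$. By Proposition 5.3.1, they fill this finite-dimensional annihilator once $Q$ is large enough. So $o(\varrho)=0$ for some lift $\varrho$. ∎

## 6. Regulators of diagonal cycles

### 6.1. Hecke algebras for GL(2)

Let $S_Q$ be the localisation of $S_{c_1'}(K_1(Q)\cap\Gamma_0(p),\mathcal O)$ at the maximal ideal defined by $\bar\rho_1$, by $U_p-\mathfrak a$, and by the $U_\ell$ for $\ell\mid NQ$. Let $R_Q$ be its Hecke algebra, so that $S_Q=\mathrm{Hom}(R_Q,\mathcal O)$. A homomorphism $f:R_Q\to B$ thus gives a normalised eigenform $G_f\in S_Q\otimes B$.

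Let $\mathbf H_Q$ be the corresponding localisation of the étale $H^1$ of the modular curve, normalised to have weights $0$ and $c_1'-1$. At $p$ it has a submodule $\mathbf H_Q^+$ with unramified quotient $\mathbf H_Q^-$. Put $\breve{\mathbf Z}_p=W(\overline{\mathbf F}_p)$.

**Theorem 6.1.1.**

1. *$R_Q$ is reduced, its eigenforms are old at $p$, and $\mathbf H_Q$ is free of rank 2 over it.*
2. *$\mathbf H_Q$ is the universal deformation of $\bar\rho_1$ which has determinant $\chi_1\varepsilon^{c_1'-1}$, is unramified outside $NQp$, and has an unramified quotient at $p$ lifting the chosen one.*
3. *There is an $R_Q$-linear form $(\mathbf H_Q^+(1-c_1')\otimes\breve{\mathbf Z}_p)^{\Gamma_p}\to R_Q$ which, at each eigenform $G$, is the pairing with its de Rham class $\omega_G$, up to the Gauss sum of $\chi_1$.*

Parts (1) and (2) are due to Wiles, Taylor–Wiles and Diamond [Wil, TW, Dia], and pass from weight 2 to weight $c_1'$ by Hida's control theorem. Part (3) is Ohta's theorem, in the form of [KLZ, Proposition 10.1.1]. It is stated there for $\Gamma_1$-levels, and descends to our level because pushforward is surjective after non-Eisenstein localisation.

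### 6.2. The regulator formula

Put $r_i=k_i'-3$ and $t_i=c_i'-2$. Our choice of weights gives
$$|t_1-t_2|<r_1-r_2\le t_1+t_2<r_1+r_2,\qquad r_2\ge1,\qquad r_1-r_2\ge3,$$
so the results of [LZ3] apply. Put $j=d-u-1$.

Fix a point $y$ of $\mathbf T$, and put $W=\mathbf U_y/\mathcal F^+$. The four Hodge–Tate weights of $W$ are negative. Those of $W(c_1'-1)$ are $j+1$ and three negative integers.

Fix also eigenvectors $\eta_y:M'\to\mathcal O$ and $G_2\in S_2$ belonging to $y$, with $\eta_y$ lying in a single automorphic representation. They define $\lambda_y:\mathcal M\to\mathcal O$ by $\lambda_y(\Theta)=\eta_y(\Theta(G_2))$. If that representation is non-generic at some $\ell\mid N_0$, then $\lambda_y\circ\Theta_\gamma=0$, by Theorem 2.2.1 and the argument of Note 2.2.2. So suppose it is $\Pi_y$.

The Shimura variety of $H$ of level $K_\gamma K_\Delta(p)$ has a cycle class on that of $\widetilde G$, with coefficients of weight $(r_1,r_2,t_1,t_2)$. This class is integral once we scale the $H$-invariant vector. On the factors of levels $K_0\mathrm{Kl}(p)$ and $K_2\cap\Gamma_0(p)$, apply a Hecke operator which kills the geometric cohomology outside degree 4 and is non-zero at $y$. Then project to $\mathbf U_y$ using a multiple of $\eta_y$ and a $p$-stabilisation of $G_2$. None of these choices depends on $Q$ or $\gamma$. We obtain integral classes
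$$z_\gamma\in H^1(\Gamma_{S\cup Q},\mathbf U_y\otimes\mathbf H_Q),$$
where $S$ is the set of primes dividing $Np$.

**Theorem 6.2.1** ([LZ3, Theorem 4.5.1 and Proposition 4.5.2]). *For each eigenform $G\in S_Q$, the localisation at $p$ of $z_\gamma(G)$ lies in $H^1_{\mathrm e}=H^1_{\mathrm f}$, and*
$$\lambda_y(\Theta_\gamma(G))=\frac{\big(1-\frac{p^{h'}}{\alpha\mathfrak b_1\mathfrak b_2}\big)\big(1-\frac{p^{h'}}{\beta\mathfrak b_1\mathfrak b_2}\big)}{(-2)^{r_2-j}(-1)^{j+1}j!}\,\big\langle\log z_\gamma(G),\ \nu\otimes\omega_G\big\rangle.$$
*Here $\alpha,\beta$ are the Hecke parameters of $\Pi_y$ of smallest valuation, $\mathfrak b_2$ is a Hecke parameter of $g_y$, and $\mathfrak b_1=p^{c_1'-1}\chi_1(p)/U_p(G)$. The vector $\nu$ spans the last step of the Hodge filtration of $\mathbf D_{\mathrm{dR}}(W^*)$, and is independent of $Q$ and $\gamma$.*

All that we use about the constant is that it is a polynomial in $U_p(G)$, independent of $Q$ and $\gamma$.

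### 6.3. Vanishing of periods

By (H1), the extension class of $\rho_1|_{\Gamma_p}\bmod p^n$ has no obstruction to lifting. We may therefore fix an ordinary lift $\varrho_p$ to $\mathcal O$, with determinant $\chi_1\varepsilon^{c_1'-1}$ and with Frobenius acting by $\mathfrak a$ on the unramified quotient. Let $\varrho_p^+$ be its rank one submodule.

The module $\mathcal F^+\mathbf U_y\otimes\varrho_p$ is the Tate dual of $W\otimes\varrho_p$. The latter has exactly one positive weight. Its crystalline Frobenius eigenvalues have complex absolute value $p^{-1/2\pm d}$, so none equals 1. Hence the dual exponential on $H^1(\mathbf Q_p,\mathcal F^+\mathbf U_y\otimes\varrho_p)$ is a non-zero map to a line.

**Proposition 6.3.1.** *Let $s_p\in H^1(\mathbf Q_p,\mathcal F^+\mathbf U_y\otimes\varrho_p)$ satisfy $\exp^*(s_p)\ne0$. There is a constant $c$, independent of $m$, $Q$ and $\gamma$, with the following property.*

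*Let $f:R_Q\to\mathcal O/p^m$ have Galois representation $\varrho_f$, and let $s\in H^1(\Gamma_{S\cup Q},\mathbf U_y\otimes\varrho_f)$. If the pair $(\varrho_f,s)$ restricts at $p$ to $(\varrho_p,s_p)\bmod p^m$, then $p^c\lambda_y(\Theta_\gamma(G_f))=0$.*

*Proof.* The linear form $\lambda_y\circ\Theta_\gamma$ on $S_Q$ is an element $P\in R_Q$. We must show that $p^cf(P)=0$. Below, "bounded" means independently of $m$, $Q$, $\gamma$ and $f$.

*Step 1: global duality.* The image of $z_\gamma$ in $H^1(\mathbf Q_p,W\otimes\mathbf H_Q^-)$ is crystalline. It is therefore torsion, since all the weights are negative. The torsion in this group has bounded exponent, because $\mathbf H_Q^-$ is unramified and $H^0(I_p,W\otimes\mathbf Q_p/\mathbf Z_p)$ is finite. So, after multiplying $z_\gamma$ by a bounded power of $p$, its image in $H^1(\mathbf Q_p,W\otimes\mathbf H_Q)$ comes from a class
$$z^+\in H^1_{\mathrm f}(\mathbf Q_p,W\otimes\mathbf H_Q^+).$$

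The local Tate pairings of $f(z_\gamma)$ with $s$ sum to zero. They vanish at the primes dividing $NQ$, where there is no local cohomology. So the pairing at $p$ vanishes:
$$\langle f(z^+),s_p^+\rangle=0,\tag{6.1}$$
where $s_p^+$ is the image of $s_p$ in $H^1(\mathbf Q_p,(W\otimes\varrho_p^+)^*(1))$. The weights show that $\exp^*(s_p^+)\ne0$.

*Step 2: interpolating the local class.* Let $\Lambda=\mathcal O[[Y]]$, mapping to $R_Q$ by $Y\mapsto U_p-\mathfrak a$. There is an unramified character $\Psi:\Gamma_p\to\Lambda^\times$, independent of $Q$, such that $\Psi(c_1'-1)$ specialises to $\mathbf H_Q^+$, and to $\varrho_p^+$ at $Y=0$. By (H3) and local duality, $s_p^+$ lifts to a class
$$\mathbf s\in H^1\big(\mathbf Q_p,W^*\otimes\Psi^{-1}(2-c_1')\big).$$

Choose an invariant basis $\mathbf b$ of $\Psi^{-1}\widehat\otimes\breve{\mathbf Z}_p$. A cocycle for $\mathbf s$ can be written as $\mathbf b\sum_i s_iY^i$, where the $s_i$ are cocycles with values in $W^*(2-c_1')\otimes\breve{\mathbf Z}_p$. The dual exponential is the map to $H^1(\Gamma_p,-\otimes\mathbf B_{\mathrm{dR}}^+)$, which can be computed on a finite truncation of $\mathbf B_{\mathrm{dR}}^+$. It is therefore continuous on the Banach space of such cocycles, and bounded on the $s_i$. Hence there is $\mathcal E\in\Lambda[1/p]$ such that
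$$\exp^*(\mathbf s)=\mathcal E\cdot\nu\otimes\mathbf b$$
at every specialisation. We have $\mathcal E(0)\ne0$.

*Step 3: comparison.* By Theorem 6.1.1(3), there is $w\in R_Q$ such that $\omega_G$ restricts to $w(G)\mathbf b$ for every eigenform $G$. At each $G$ we have
$$\langle z^+,\mathbf s\rangle=\langle\log z^+,\exp^*\mathbf s\rangle.$$
Since $R_Q$ is reduced, Theorem 6.2.1 gives the identity
$$\mathcal E\cdot P=\Upsilon\cdot w\cdot\langle z^+,\mathbf s\rangle\qquad\text{in }R_Q[1/p],$$
where $\Upsilon\in\Lambda[1/p]$ is independent of $Q$ and $\gamma$. The elements $P$, $w$ and $\langle z^+,\mathbf s\rangle$ all lie in $R_Q$.

Clear the fixed denominators of $\mathcal E$ and $\Upsilon$, and apply $f$. The right side vanishes by (6.1). Since $f(Y)=0$, a fixed non-zero multiple of $\mathcal E(0)$ kills $f(P)$. ∎

## 7. Proof of the main theorem

Suppose that $H^1_{\mathrm f}(\mathbf Q,T_0[1/p])\ne0$. Since $H^0(\mathbf Q,\overline V)=0$, this space contains a class $s_0\in H^1(\Gamma_S,T_0)$ with non-zero reduction.

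The image of $s_0$ in $H^1(\mathbf Q_p,T/\mathcal F^+)$ is torsion, because $V/\mathcal F^+$ has no positive weights and no invariants. That group is torsion-free by (H3). So the localisation of $s_0$ comes from $H^1(\mathbf Q_p,\mathcal F^+T)$.

*Local data.* Keep the integers $a<n$ and $d$ of §4. By (H3) we have $H^2(\mathbf Q_p,\mathcal F^+\overline V)=0$, so $x$ induces a surjection
$$H^1(\mathbf Q_p,\mathcal F^+\mathbf U\otimes\varrho_p)\longrightarrow H^1(\mathbf Q_p,\mathcal F^+T/p^n).$$
The lifts of the localisation of $s_0$ form a coset of a lattice, which is not contained in a finite union of hyperplanes. We may therefore choose a lift $s_p$ with $\exp^*(y(s_p))\ne0$ for every point $y$ of $\mathbf T$. At each $\ell\mid N$, we take the local pair $(\rho_1\otimes\varepsilon^d,0)$.

*Choice of precision.* Choose finitely many functionals $\lambda_y$ as in §6.2 which form a basis of the dual of $\mathcal M[1/p]$. They embed $\mathcal M$ in a free module, with cokernel killed by some $p^{c'}$. Let $c$ be a constant as in Proposition 6.3.1 which works for all of them, with the classes $y(s_p)$. Put
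$$m=n+c+c',\qquad B=\mathbf T/p^m.$$

*The global deformation.* Apply Theorem 5.1.1 to $x:B\to\mathcal O/p^n$, with the pair $(\rho_1,s_0)\bmod p^n$ and the local pairs just chosen. We obtain a set $Q$ and a pair $(\varrho,s)$ over $B$. By Theorem 6.1.1(2), $\varrho$ arises from a homomorphism $f:R_Q\to B$. The eigenform $G_f\in S_Q\otimes B$ satisfies
$$x(G_f)^{[p]}=g_1^{[NQp]}\bmod p^n.$$

*The contradiction.* By Proposition 4.4.2, choose $\gamma$ such that $P_\gamma(Q)$ divides $p^a$. Extend $\Theta_\gamma$ to a $B$-linear map $S_Q\otimes B\to\mathcal M/p^m$, and put $\Theta=\Theta_\gamma(G_f)$.

Each $\lambda_y$ is $y$-linear, so $\lambda_y(\Theta)=\lambda_y(\Theta_\gamma(G_{y\circ f}))$. By Proposition 6.3.1, this is divisible by $p^{m-c}$. Hence $\Theta$ is divisible by $p^{m-c-c'}=p^n$, and so $\lambda_x(\Theta)=0$.

On the other hand, $\lambda_x$ is $x$-linear, so Proposition 4.5.1 gives
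$$\lambda_x(\Theta)=\lambda_x\big(\Theta_\gamma(x(G_f))\big)=P_\gamma(Q)\bmod p^n.$$
This is non-zero, since $n>a$. The contradiction proves Theorem 2.4.1. ∎

## 8. Abelian surfaces

### 8.1. Proof of Theorem A

By the theorem of Khare and Wintenberger, $\rho_1$ and $\rho_2$ arise from newforms of weight 1, so we are in case (S). Let $p$ be a large prime as in part (2) of the theorem. We check the hypotheses of Theorem 2.4.1.

**(H1)** holds because $A$ is ordinary and $\rho_1(\mathrm{Frob}_p)$ is non-scalar of order prime to $p$.

**(H2).** By Serre's open image theorems, the image of Galois on $A[p]$ is $G(\mathbf F_p)$ in the first case, and contains $H(\mathbf F_p)$ with index 2 in the second. The field $F\cap\mathbf Q(A[p^\infty])$ is unramified at every prime, so it is $\mathbf Q$. Since $p\nmid[F:\mathbf Q]$, all parts of (H2) follow.

**(H3).** At $\ell\mid N$, this holds for large $p$ because $A$ has finite torsion over the completions of $F$. At $p$, it follows from $p\nmid\#A(\mathbf F_{\mathfrak p})$.

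**Condition (2.1).** Take $T_0=T_pA\otimes\rho$. Since $A[p]$ is absolutely irreducible over $F$, it suffices to check the corresponding statements for $\bar\rho\subset\bar\rho_1\otimes\bar\rho_2$. Identify the latter with $2\times2$ matrices, with the determinant as quadratic form and with $\mathfrak g$ acting by left multiplication.

A non-zero stable isotropic subspace would give a stable line in $\bar\rho_1$ or $\bar\rho_2$, so there is none. It follows that $\bar\rho$ is non-degenerate. It also has multiplicity one, since two copies would contain an isotropic copy over $\overline{\mathbf F}$.

After a change of basis, $\bar\rho$ contains the identity matrix. As $\dim\rho\ge2$, it also contains a non-scalar matrix $y$. Then $\mathfrak g\bar\rho$ contains both $\mathfrak g$ and $\mathfrak gy\not\subset\mathfrak g$, so it is the whole space.

Theorem 2.4.1 now gives $H^1_{\mathrm f}(\mathbf Q,V_pA\otimes\rho)=0$. By the descent sequence, $\rho$ occurs neither in $A(F)\otimes\overline{\mathbf Q}_p$ nor in the rational Tate module of $\mathrm{Sha}(A/F)$.

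It remains to show that such primes have positive lower density. Consider the $p$ whose Frobenius in $F$ is a complex conjugation, and which in the second case also split in the quadratic field. These have positive density. For them $\rho_1(\mathrm{Frob}_p)$ is non-scalar and $\mathbf F_{\mathfrak p}=\mathbf F_{p^2}$.

Let $Y^4-a_1Y^3+a_2Y^2-pa_1Y+p^2$ be the characteristic polynomial of Frobenius on $A$. The remaining conditions fail only if $p$ divides $a_2$ or $1\pm a_1+a_2$. By the Weil bounds, one of these numbers then equals $rp$ for a bounded integer $r$. Each of these finitely many equations defines a proper closed subset of the connected $\ell$-adic monodromy group, which is $G$ or $H$. By Chebotarev's theorem, the exceptions have density zero. ∎

### 8.2. Proof of Corollary B

We follow [DR, §6]. Let $\varsigma$ be the non-trivial automorphism of $K$. The character $\chi_+/\chi_-$ is trivial on $\mathbf A^\times$, so it equals $\psi_2/\psi_2^\varsigma$ for some finite order character $\psi_2$ of $K$. After twisting by a Dirichlet character, $\psi_2$ is unramified at the bad primes of $A$.

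Since $\chi_+/\chi_-$ is totally odd, $\psi_2$ has mixed signature, and so does $\psi_1=\chi_+\psi_2^{-1}$. The representations $\rho_i=\mathrm{Ind}_K^{\mathbf Q}\psi_i$ are therefore odd and irreducible. They satisfy
$$\det\rho_1\cdot\det\rho_2=1,\qquad\rho_1\otimes\rho_2=\mathrm{Ind}\,\chi_+\oplus\mathrm{Ind}\,\chi_-.$$
If $\chi^2\ne1$, then $\mathrm{Ind}\,\chi$ is irreducible, and Theorem A applies to it. ∎
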